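\documentclass{amsart}
\usepackage{amssymb,mathtools}
\newcommand\C{{\mathbb C}}\newcommand\R{{\mathbb R}}
\newcommand\E{{\mathbb E}}\newcommand\Pone{{\widehat\C}}
\newcommand\cS{{\mathcal S}}\newcommand\cT{{\mathcal T}}
\newcommand\cU{{\mathcal U}}\newcommand\cE{{\mathcal E}}
\newcommand\sfX{{\sf X}}\newcommand\sfx{{\sf x}}\newcommand\sfA{{\sf A}}
\DeclareMathOperator\Teich{Teich}\DeclareMathOperator\dist{dist}
\DeclareMathOperator\len{len}\DeclareMathOperator\tw{tw}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand\themainthm{\Alph{mainthm}}
\numberwithin{equation}{section}

\begin{document}
\title[Contraction in the mean]{Correspondences on moduli space: contraction in the mean and rationality of random Thurston maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a Thurston map with any number of marked points, obstructed or not, whose orbifold is not $(2,2,2,2)$. We show that the correspondence induced by $f$ on moduli space contracts exponentially on average over its branches.

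As a consequence, a random composition of $n$ twists of $f$ is equivalent to a rational map with probability exponentially close to $1$. The mapping class biset of $f$, which in general is not contracting, contracts word length exponentially in the mean. The topological degree of the correspondence exceeds all its other dynamical degrees, and its periodic points equidistribute.

All of this comes from a statement about curves: the Thurston matrix of $f$, averaged over the mapping class group, has spectral radius less than $1$.
\end{abstract}
\maketitle

\section*{Prologue}
Thurston's theorem~\cite{DH} decides whether a post-critically finite branched covering of the sphere is equivalent to a rational map. It does not say how often the answer is yes. For surface homeomorphisms the corresponding question has a well-known answer: a long random product of mapping classes is pseudo-Anosov~\cite{Ri,Ma}.

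The natural family attached to a Thurston map consists of its twists by mapping classes and their compositions. This family is organized by a correspondence on moduli space~\cite{Ko,KPS}, or equivalently by the mapping class biset~\cite{BN,BD}. For hyperbolic polynomials the biset is contracting~\cite{Ne}. Bartholdi, Dudko and Pilgrim~\cite{BDP} point to obstructed twists as the reason why contraction fails in general. They recover a weak form of it at a fixed point when there are four marked points, and they propose a program for higher dimensions.

We show that averaging over branches restores exponential contraction. This holds in every dimension, needs no fixed point, and covers all Thurston maps outside the classical Latt\`es family. In particular, obstructions are exponentially rare among long compositions.

\section{Introduction}
Fix a finite set $P\subset S^2$ with $p\coloneqq\#P\ge4$. Throughout, $f\colon(S^2,P)\to(S^2,P)$ is a \emph{Thurston map}: an orientation-preserving branched covering of degree $d\ge2$ such that $P$ contains $f(P)$ and the critical values. We say that $f$ is of \emph{Latt\`es type} if its orbifold has signature $(2,2,2,2)$. We call a Thurston map \emph{rational} if it is conjugate, up to isotopy relative to $P$, to a rational function.

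Let $G$ be the pure mapping class group of $(S^2,P)$, with a word norm $|\cdot|$. The subgroup
\[H_f\coloneqq\{h\in G: h\circ f\simeq f\circ h'\text{ for some }h'\in G\}\]
has finite index $D$. A \emph{basis} is a set $\sfX=\{t\circ f\}$, where $t$ runs over representatives of $G/H_f$. A \emph{twisted iterate of length $n$} is a map
\begin{equation}\label{eq:Fn}
f_n=g_1\circ f\circ g_2\circ f\circ\cdots\circ g_n\circ f,\qquad g_i\in G.
\end{equation}

\begin{mainthm}[Random twisted iterates are rational]\label{thm:A}
Suppose that $f$ is not of Latt\`es type. Then there is $\epsilon>0$ with the following property. Let $\nu$ be a finitely supported probability measure on $G$ that gives mass at most $(1+\epsilon)/D$ to each coset $gH_f$, and let the $g_i$ in~\eqref{eq:Fn} be independent with law $\nu$. Then there are $C,c>0$ such that, with probability at least $1-Ce^{-cn}$, the map $f_n$ is rational, and so is $g\circ f_n$ for every $g\in G$ with $|g|\le cn$.
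\end{mainthm}

One may take for $\nu$ the uniform measure on any set of coset representatives, or the law of a lazy simple random walk on $G$ at any sufficiently large time.

\subsection{The mapping class biset}
For $g\in G$ and $\sfx\in\sfX$ there are unique $\sfx^g\in\sfX$ and $g|_\sfx\in G$ with $g\circ\sfx\simeq\sfx^g\circ g|_\sfx$; see~\cite[\S3]{BDP}. We identify a word $v=\sfx_1\dots\sfx_n\in\sfX^n$ with the map $\sfx_1\circ\cdots\circ\sfx_n$. Moving $g$ past the letters one at a time gives
\[g\circ v\simeq v^g\circ g|_v,\]
and $v\mapsto v^g$ is a permutation of $\sfX^n$. For $v=f^n$, the sequence $g|_v$ is an $\sfX$-ray in the sense of~\cite{BDP}.

The biset is contracting when $|g|_v|\le C(\eta^n|g|+1)$ for some $\eta<1$ and all $g$, $n$ and $v\in\sfX^n$. An obstructed twist rules this out~\cite[Remark~(2)]{BDP}. The averaged inequality always holds.

\begin{mainthm}[Contraction in the mean]\label{thm:B}
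Suppose that $f$ is not of Latt\`es type, and let $\sfX$ be a basis. There are $C>0$ and $\eta<1$ such that
\[\frac1{D^n}\sum_{v\in\sfX^n}\big|\,g|_v\big|\le C\big(\eta^n|g|+1\big)\qquad\text{for all }g\in G,\ n\ge0.\]
\end{mainthm}

\subsection{The correspondence}
Let $\cS$ be the moduli space of $(S^2,P)$, of dimension $k\coloneqq p-3$. The map $f$ induces a correspondence $F=\phi,\rho\colon\cT\rightrightarrows\cS$ in which $\phi$ is a covering of degree $D$. Write $\phi_n,\rho_n\colon\cT_n\rightrightarrows\cS$ for its $n$th iterate, and
\[\operatorname{Fix}_n\coloneqq\{t\in\cT_n:\phi_n(t)=\rho_n(t)\}.\]
A point of $\operatorname{Fix}_n$ is a rational function that realizes a twisted iterate of length $n$, together with its decomposition into $n$ factors.

Embed $\cS$ in $\Pone^k$ by normalizing three marked points to $0,1,\infty$, and let $\alpha$ be the sum of the Fubini--Study forms of the factors. The \emph{dynamical degrees} are
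\[\Theta_j\coloneqq\limsup_{n\to\infty}\Big(\int_{\cT_n}\rho_n^*\alpha^j\wedge\phi_n^*\alpha^{k-j}\Big)^{1/n},\qquad 0\le j\le k.\]
Thus $\Theta_0=D$ is the topological degree.

\begin{mainthm}[Dominant degree and equidistribution]\label{thm:C}
Suppose that $f$ is not of Latt\`es type. Then $\Theta_j<\Theta_0$ for all $j\ge1$, and $\#\operatorname{Fix}_n=(1+o(1))D^n$. There is a probability measure $\mu$ on $\cS$ such that, for every $s\in\cS$,
\[\frac1{D^n}\sum_{\phi_n(t)=s}\delta_{\rho_n(t)}\to\mu\qquad\text{and}\qquad\frac1{D^n}\sum_{t\in\operatorname{Fix}_n}\delta_{\phi_n(t)}\to\mu\qquad\text{weakly.}\]
\end{mainthm}

\subsection*{Remarks}
\begin{enumerate}
\item Compositions cannot be avoided in Theorem~\ref{thm:A}. The cubic map with four fixed simple critical points has no rational twist~\cite[\S3]{BDP}. By Theorem~\ref{thm:A}, almost all long compositions of its twists are nevertheless rational.

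\item Maps of Latt\`es type must be excluded. Let $p=4$ and let $f$ be the quotient of multiplication by $3$ on a torus. Then $f_n\simeq g_1\cdots g_n\circ f^n$, which is rational only if $g_1\cdots g_n=1$.

\item The closest earlier result is due to Ramadas~\cite{Ra}, following computations of Koch and Roeder~\cite{KR}. She proved that the $\Theta_j$ never increase with $j$, and that they decrease strictly if $f$ has a periodic critical point. For $p=4$ the inequality $\Theta_1<\Theta_0$ is an area argument, attributed to Parry in~\cite[\S2]{BDP}. The inequality in Theorem~\ref{thm:C} is new for $p\ge5$ without periodic critical points. Equidistribution is the expected consequence of a dominant degree~\cite{DS,DNT}; we prove it directly, and do not assume that $\rho$ is dominant. We know of no earlier general result of the kind of Theorem~\ref{thm:A} or~\ref{thm:B}.

\item The conjecture of~\cite{BDP} on $\sfX$-rays, and Pilgrim's conjecture on curve attractors, concern the single direction $f,f,f,\dots$ for a rational $f$. See~\cite{BLMW,WZ} for polynomials and~\cite{KP} for a list of known cases. An average over directions does not control any one of them, and we do not decide these conjectures.
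\end{enumerate}

\subsection{Outline of the proof}
The \emph{type} of an essential curve is the partition of $P$ that it induces. There are finitely many types, and $G$ acts transitively on the curves of each type. For a function $\ell$ of the type, extended by $0$ to inessential curves, set
\begin{equation}\label{eq:A}
\sfA\ell(\gamma)\coloneqq\frac1D\sum_{\sfx\in\sfX}\ \sum_{\gamma'\subset\sfx^{-1}(\gamma)}\frac{\ell(\gamma')}{\deg(\gamma'\to\gamma)}.
\end{equation}
This depends only on the type of $\gamma$, and not on $\sfX$. We call $\sfA$ the \emph{mean Thurston matrix} and write $\lambda(f)$ for its spectral radius.

\begin{mainthm}[No obstruction in the mean]\label{thm:D}
Every Thurston map satisfies $\lambda(f)\le1$, with equality if and only if $f$ is of Latt\`es type.
\end{mainthm}

Suppose that $\lambda(f)\ge1$. We construct an eigenfunctional $\omega$ of $\sfA$ that satisfies the linear relations among Dehn twists. We then distribute a total mass $2$ over $P$, in a way that is invariant under pushing forward by $f$. These masses should be thought of as the curvatures of a flat cone metric, as in~\cite{Th}.

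Call a curve \emph{balanced} if both its sides have mass $1$. The mass of the lighter side of a curve defines a function $L$. The key identity~\eqref{eq:key} says that, modulo the relations, $\sfA L=L-2\langle e\rangle$ with $e\ge0$. So $\omega$ only sees curves on which $e$ vanishes. A monodromy argument shows that $\omega$ in fact only sees balanced curves. The relations then force $f$ to be a covering of a Euclidean orbifold, and this orbifold has a balanced curve, so it is $(2,2,2,2)$.

When $\lambda(f)<1$, random pullbacks return quickly to the thick part of moduli space, where the derivative contracts by a definite factor. This gives Proposition~\ref{prop:mean}, from which Theorems~\ref{thm:A}, \ref{thm:B} and~\ref{thm:C} follow. Here we use familiar devices: a drift function as in~\cite{EM}, the weighted norm of~\cite{HM}, backward iteration of random maps~\cite{DF}, and the construction of periodic points from inverse branches~\cite{BrD}.

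\subsection{Table of contents}
\S\ref{s:back} recalls the pullback map. \S\ref{s:cuts} derives the relations satisfied by $\sfA$, and \S\ref{s:D} proves Theorem~\ref{thm:D}. \S\ref{s:mean} passes from curves to derivatives. \S\ref{s:AB} proves Theorems~\ref{thm:A} and~\ref{thm:B}, and \S\ref{s:C} proves Theorem~\ref{thm:C}.

\subsection{Conventions and notation}
Curves are simple and closed. A \emph{lift} of a curve $\gamma$ is a component $\gamma'$ of its preimage, and $\deg\gamma'$ is the degree of $\gamma'\to\gamma$. The local degree of $f$ at $x$ is $\deg_x$. The symbol $\E_v$ denotes the average over $v\in\sfX^n$. Constants $C$ may change from line to line. They may depend on $f$, $\sfX$, $\nu$, the word norm and a base point, but not on $n$ unless this is indicated.

\section{Thurston maps and correspondences on moduli space}\label{s:back}
We use standard facts on Teichm\"uller space $\Teich\coloneqq\Teich(S^2,P)$ from~\cite{Hu}. It carries the Teichm\"uller metric $\dist=\frac12\log K$, with Finsler norm $\|\cdot\|$. By Royden's theorem this is the Kobayashi metric. Fix a base point $\star\in\Teich$, and let $\pi\colon\Teich\to\cS$ be the universal covering.

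Every Thurston map or mapping class $h$ induces a holomorphic, hence $1$-Lipschitz, pullback map $\sigma_h$ of $\Teich$, and $\sigma_{h\circ h'}=\sigma_{h'}\circ\sigma_h$. A Thurston map $h$ is rational if and only if $\sigma_h$ has a fixed point~\cite{DH}. The $\sigma_g$ with $g\in G$ are the deck transformations of $\pi$.

Put $\cT\coloneqq\Teich/H_f$. The maps $\pi$ and $\pi\circ\sigma_f$ descend to $\phi$ and $\rho$, which are algebraic~\cite{Ko,KPS}. The space $\cT_n$ consists of the chains $(t_1,\dots,t_n)$ in $\cT$ with $\rho(t_i)=\phi(t_{i+1})$. The $D^n$ maps $\pi\circ\sigma_v$, for $v\in\sfX^n$, are the branches of $\rho_n\circ\phi_n^{-1}$ lifted to $\Teich$. They are permuted by $G$, since
\begin{equation}\label{eq:section}
\sigma_v\circ\sigma_g=\sigma_{g|_v}\circ\sigma_{v^g}.
\end{equation}

The next lemma is classical for iterates~\cite{DH,BCT}. We recall the argument, because we need it for twisted iterates.

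\begin{lem}\label{lem:strict}
Suppose that $f$ is not of Latt\`es type. If $h$ is a twisted iterate of length $m\ge2p+2$, then $\|d\sigma_h\|<1$ at every point.
\end{lem}
\begin{proof}
The dual of $d\sigma_h$ is a composition of $m$ push-forward operators on integrable quadratic differentials. They are induced by rational functions $R_1,\dots,R_m$ that realize twists of $f$. If the norm is $1$, there are non-zero differentials $q_0,\dots,q_m$, with simple poles in $P$, such that $q_{j-1}=(R_j)_*q_j$ and all $q_j$ have the same norm. Equality in the triangle inequality gives $R_j^*q_{j-1}=d\,q_j$.

Let $Z_j\subset P$ be the set of poles of $q_j$, so $\#Z_j\ge4$. Then $Z_j$ is the set of non-critical $R_j$-preimages of $Z_{j-1}$. The local degrees at the critical points add up to at most $4d-4$, so
\[\#Z_j-4\ge d\,(\#Z_{j-1}-4).\]
Equality holds only if all critical points are simple and map into $Z_{j-1}$. Since $\#Z_m\le p$, we get $\#Z_j=4$ for $j\le p+2$. So all critical points are simple, and $Z_0,\dots,Z_{p+1}$ contain the critical values.

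As $f(Z_j)\subset Z_{j-1}$, the set $Z_1$ contains the post-critical set of $f$. It has four points, none of them critical. So the orbifold of $f$ has at most four cone points, all of order $2$. Its Euler characteristic is at most $0$ by~\cite[\S9]{DH}, so $f$ is of Latt\`es type.
\end{proof}

\section{Cuts and the transfer}\label{s:cuts}
\subsection{Averages}
We need to keep track of peripheral curves. Let $\Sigma$ be the complement in $S^2$ of small open discs around the points of $P$. Then $\Sigma'\coloneqq f^{-1}(\Sigma)$ has one hole for each point of $P'\coloneqq f^{-1}(P)\supset P$. Let $\widehat G$ be the mapping class group of $\Sigma$ relative to its boundary.

Choose a point on each boundary circle of $\Sigma$. The group $\widehat G$ acts on the finite set of degree $d$ coverings of $\Sigma$ with labelled fibres over these points. Let $N$ be the kernel of this action. It is normal of finite index, and each of its elements lifts to a unique mapping class of $\Sigma'$ that fixes $\partial\Sigma'$ pointwise.

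A \emph{cut} is an unordered partition of $P$ into two non-empty parts. It is \emph{peripheral} if one part is a single point, and \emph{essential} otherwise. The cuts are the $\widehat G$-orbits of non-trivial curves in $\Sigma$. We regard a function on cuts as a function on curves, equal to $0$ on trivial ones. Let $\cE$ be the space of functions that vanish on peripheral cuts.

For an $N$-invariant function $\Phi$ on non-trivial curves of $\Sigma$, define a function on cuts by
\[\langle\Phi\rangle(\gamma)\coloneqq\frac1{[\widehat G:N]}\sum_{t\in\widehat G/N}\Phi(t\gamma).\]
For a function $\ell$ on curves of $\Sigma'$ that depends only on the induced partition of $P'$, put
\[\ell^f(\gamma)\coloneqq\sum_{\gamma'\subset f^{-1}(\gamma)}\frac{\ell(\gamma')}{\deg\gamma'}.\]
This function is $N$-invariant. For a function $\ell$ on cuts, set $\sfA\ell\coloneqq\langle\ell^f\rangle$. Peripheral curves have no essential lifts, so $\sfA\cE\subset\cE$. On $\cE$ this operator agrees with~\eqref{eq:A}, because $\ell^f$ is $H_f$-invariant. The number $\lambda(f)$ is its spectral radius on $\cE$.

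\subsection{Relations}
Let $s_{xy}(\gamma)$ be $1$ if $\gamma$ separates $x$ from $y$, and $0$ otherwise; in particular $s_{xx}=0$. Let $\cU$ be the span of the $s_{ab}$ with $a,b\in P$.

\begin{lem}[Transfer]\label{lem:transfer}
For all $x,y\in P'$ we have $\langle s_{xy}^f\rangle\in\cU$. In particular $\sfA\cU\subset\cU$.
\end{lem}
\begin{proof}
For $a\ne b$ in $P$, filling in all other holes of $\Sigma$ gives an annulus. This defines a homomorphism $\tw_{ab}\colon\widehat G\to\mathbb Z$, whose value on the Dehn twist $T_\gamma$ is $s_{ab}(\gamma)$.

The functions $s_{ab}$ are linearly independent. Indeed, add the values of $s_{ab}$ on the cuts defined by $\{y\}$ and $\{z\}$, and subtract its value on the cut defined by $\{y,z\}$. The result is $2$ if $\{y,z\}=\{a,b\}$ and $0$ otherwise. The group $\widehat G$ is the product of the pure braid group on $p-1$ strands with $\mathbb Z^{p-1}$ (see~\cite{FM}), so its abelianization has rank $\binom p2$. Hence the $\tw_{ab}$ span $\operatorname{Hom}(\widehat G,\R)$. The values of any homomorphism $\widehat G\to\R$ on Dehn twists therefore form an element of $\cU$.

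Let $x\neq y$. Lifting to $\Sigma'$ and applying $\tw_{xy}$ gives a homomorphism $N\to\R$. Its average under conjugation by $\widehat G/N$ extends to a homomorphism on $\widehat G$, by the transfer. For sufficiently divisible $m$, the element $T_\gamma^m$ lies in $N$ and lifts to $\prod_{\gamma'}T_{\gamma'}^{m/\deg\gamma'}$ (compare~\cite{Pi}). So the value of the extension on $T_\gamma$ is $\langle s^f_{xy}\rangle(\gamma)$.
\end{proof}

For a linear functional $\omega$ on functions of cuts, we write
\[\omega(\ell)=\sum_{c\text{ essential}}\omega_c\,\ell(c)-\sum_{y\in P}\psi_y\,\ell(\{y\}),\]
where $\{y\}$ stands for the peripheral cut around $y$. The notation recalls the boundary divisors and $\psi$-classes of the compactified moduli space, which are the tools of~\cite{Ra}. We will not need this interpretation.

\begin{lem}\label{lem:omega}
Suppose that $\lambda\coloneqq\lambda(f)>0$. There is a functional $\omega$ that vanishes on $\cU$ and satisfies $\omega\circ\sfA=\lambda\omega$, such that the $\omega_c$ are non-negative and not all zero. Moreover $\psi_y>0$ for every $y\in P$.
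\end{lem}
\begin{proof}
For distinct $y,a,b\in P$, the function
\begin{equation}\label{eq:psi}
\tfrac12(s_{ya}+s_{yb}-s_{ab})\in\cU
\end{equation}
is the indicator of the cuts that separate $y$ from both $a$ and $b$. The only peripheral cut among them is $\{y\}$. So every function on cuts lies in $\cE+\cU$.

Let $\omega^0$ be the functional with all $\omega^0_c=1$ and all $\psi^0_y=2^{p-3}-1$. Two given points are separated by $2^{p-2}-2$ essential cuts, so $\omega^0$ vanishes on $\cU$. For $t>\lambda$, the series $\omega^t\coloneqq\sum_{j\ge0}t^{-j}\omega^0\circ\sfA^j$ converges on $\cE$ and vanishes on $\cU$. It satisfies $\omega^t\circ\sfA=t(\omega^t-\omega^0)$.

The entries of the non-negative matrix $\sfA^j|_\cE$ add up to at least $\lambda^j$. So $\sum_c\omega^t_c\to\infty$ as $t\downarrow\lambda$. Let $\omega$ be a limit point of $\omega^t/\sum_c\omega^t_c$.

By~\eqref{eq:psi}, $\psi_y$ is the sum of $\omega_c$ over the essential cuts that separate $y$ from $a$ and $b$. Choose $c$ with $\omega_c>0$, and choose $a,b$ in the part of $c$ that does not contain $y$. This gives $\psi_y>0$.
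\end{proof}

\section{Proof of Theorem~\ref{thm:D}}\label{s:D}
\subsection{Invariant masses}
Consider the functions $\beta\colon P\to[0,1]$ of total mass $2$, extended by $0$ to $S^2$. The formula
\[\beta'_y\coloneqq\frac1d\sum_{x\in f^{-1}(y)}(\deg_x-1+\beta_x)=1-\frac1d\sum_{x\in f^{-1}(y)}(1-\beta_x)\]
defines another such function, by the Riemann--Hurwitz formula. The map $\beta\mapsto\beta'$ is an affine self-map of a compact convex set, so it has a fixed point. From now on
\begin{equation}\label{eq:beta}
\sum_{x\in f^{-1}(y)}(\deg_x-1+\beta_x)=d\,\beta_y\qquad\text{for all }y\in P.
\end{equation}

The two sides of a curve $\gamma$ in $S^2-P$ have masses $1-b(\gamma)$ and $1+b(\gamma)$, for some $b(\gamma)\in[0,1]$. The curve is \emph{balanced} if $b(\gamma)=0$. Otherwise it has a \emph{light} side and a \emph{heavy} side. For $x\notin\gamma$ put
\[L(\gamma)\coloneqq1-b(\gamma),\qquad b_x(\gamma)\coloneqq\begin{cases}b(\gamma)&\text{if $x$ lies on the light side of $\gamma$,}\\0&\text{otherwise.}\end{cases}\]
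The function $L$ vanishes on trivial curves, so it is a function on cuts. The mass of the side that does not contain $x$ is
\[\sum_{a\in P}\beta_as_{ax}=L+2b_x.\]
By Lemma~\ref{lem:transfer},
\begin{align}
L+2b_y&\in\cU&&\text{for all }y\in P,\label{eq:rel1}\\
\sfA L+2\langle b_x^f\rangle&\in\cU&&\text{for all }x\in P'.\label{eq:rel2}
\end{align}

\begin{lem}\label{lem:L0}
There is a non-negative $L_0\in\cE$ with $L-L_0\in\cU$.
\end{lem}
\begin{proof}
Divide a circle of length $2$ into arcs of lengths $\beta_a$, for $a\in P$. Let $m_{ab}$ be the length of the part of arc $a$ whose antipode lies in arc $b$. Then $m_{ab}=m_{ba}$ and $\sum_bm_{ab}=\beta_a$. Also $m_{aa}=0$, since $\beta_a\le1$. Put $L_0\coloneqq L-\sum_{\{a,b\}}m_{ab}s_{ab}$. If a part $I$ of a cut has mass at most $1$, the value of $L_0$ on this cut is $2\sum_{\{a,b\}\subset I}m_{ab}$. This is non-negative, and zero if $I$ is a single point.
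\end{proof}

\subsection{The key identity}
For $y\in P$ and a non-trivial curve $\gamma$ in $\Sigma$, put
\[e_y(\gamma)\coloneqq\sum_{x\in f^{-1}(y)}\frac{\deg_x}d\,b_x^f(\gamma)\ \ge0.\]

\begin{lem}\label{lem:drop}
The function $e\coloneqq e_y-b_y$ does not depend on $y$. It is non-negative and vanishes on peripheral curves. Moreover
\begin{equation}\label{eq:key}
\sfA L-L+2\langle e\rangle\in\cU.
\end{equation}
If $e(\gamma)=0$ and $\gamma'$ is an unbalanced lift of $\gamma$, then $\gamma$ is unbalanced, and the light side of $\gamma'$ is a component of the preimage of the light side of $\gamma$.
\end{lem}
\begin{proof}
Let $n_y(W)$ be the number of preimages of $y$ in a set $W$, with multiplicity. Then
\[e_y(\gamma)=\frac1d\sum_{\gamma'}\frac{b(\gamma')}{\deg\gamma'}\,n_y(\text{light side of }\gamma').\]
This depends only on the side of $\gamma$ that contains $y$, and so does $b_y(\gamma)$.

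Let $y$ lie in a side $S$ of $\gamma$, and $z\in P$ in the other side. For a lift $\gamma'$, let $S'$ be the side of $\gamma'$ along which it borders $f^{-1}(S)$. The degree of each component of $f^{-1}(S^2-\gamma)$ is the sum of the degrees of its boundary curves. Summing over the components inside $S'$ gives $n_y(S')-n_z(S')=\deg\gamma'$. On the other side of $\gamma'$ the difference is $-\deg\gamma'$. Hence
\[e_y(\gamma)-e_z(\gamma)=\frac1d\sum_{\gamma'}\big(1-\beta(S')\big).\]
Let $U$ be a component of $f^{-1}(S)$ with $r$ boundary curves. Its $r$ complementary discs have total mass $2-\beta(U)$. So its boundary curves contribute $2-\beta(U)-r=\chi(U)-\beta(U)$ to the sum. By the Riemann--Hurwitz formula and~\eqref{eq:beta},
\[\sum_U\big(\chi(U)-\beta(U)\big)=d-\sum_{x\in f^{-1}(S\cap P)}(\deg_x-1+\beta_x)=d\,\big(1-\beta(S)\big).\]
Therefore $e_y(\gamma)-e_z(\gamma)=1-\beta(S)=b_y(\gamma)-b_z(\gamma)$. This proves that $e$ is independent of $y$.

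Choosing $y$ outside the light side of $\gamma$ gives $e(\gamma)=e_y(\gamma)\ge0$. If $\gamma$ is peripheral around $z$, take $y\ne z$. Each lift then bounds a small disc of mass at most $1$ that contains no preimage of $y$. So $e(\gamma)=0$.

To obtain~\eqref{eq:key}, average~\eqref{eq:rel2} over $x\in f^{-1}(y)$ with weights $\deg_x/d$, and subtract~\eqref{eq:rel1}.

Finally, suppose that $e(\gamma)=0$, and let $\Delta'$ be the light side of an unbalanced lift. Then $\Delta'$ contains no preimage of any $y\in P$ outside the light side of $\gamma$. Both sides of $\gamma$ meet $P$. So every component of $f^{-1}(S^2-\gamma)$ inside $\Delta'$ lies over a light side. Hence $\gamma$ has a light side. Adjacent components lie over different sides, so there is only one component inside $\Delta'$.
\end{proof}

For the next two subsections, assume that $\lambda\coloneqq\lambda(f)\ge1$, and let $\omega$ be given by Lemma~\ref{lem:omega}. Call an essential cut $c$, and every curve inducing it, \emph{charged} if $\omega_c>0$. Since $\omega\circ\sfA=\lambda\omega$, essential lifts of charged curves are charged.

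Applying $\omega$ to~\eqref{eq:key} gives
\[(\lambda-1)\,\omega(L)+2\,\omega(\langle e\rangle)=0.\]
Both terms are non-negative, by Lemmas~\ref{lem:L0} and~\ref{lem:drop}. Thus
\begin{equation}\label{eq:zero}
(\lambda-1)\,\omega(L)=0,\qquad\text{and}\qquad e(\gamma)=0\text{ for every charged curve }\gamma.
\end{equation}

\subsection{Unbalanced curves}
\begin{prop}\label{prop:balanced}
Every charged curve is balanced.
\end{prop}
\begin{proof}
For $x\in P$ define $\ell_x\in\cE$ as follows. If $c$ is an essential unbalanced cut whose light part $I$ contains $x$, put $\ell_x(c)\coloneqq\#I-1$. Otherwise put $\ell_x(c)\coloneqq0$. Let $a_x\coloneqq\omega(\ell_x)\ge0$. We must show that all $a_x$ vanish.

\emph{Step 1: an inequality.} Let $\gamma$ be charged. By~\eqref{eq:zero} and Lemma~\ref{lem:drop}, a lift contributes to $\ell_x^f(\gamma)$ only in the following situation: $\gamma$ has a light side $\Delta$, and the lift bounds a disc $\Delta'\ni x$ that is a component of $f^{-1}(\Delta)$. There is at most one such lift. Let $I\coloneqq\Delta\cap P$, and let $m$ be the degree of $\Delta'\to\Delta$. By the Riemann--Hurwitz formula,
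\begin{equation}\label{eq:count}
\#(\Delta'\cap P)-1\le\#(\Delta'\cap P')-1=m\,(\#I-1).
\end{equation}
Hence $\ell_x^f(\gamma)\le\ell_{f(x)}(\gamma)$, and so $\lambda a_x\le a_{f(x)}$.

\emph{Step 2: the case of equality.} Suppose that some $a_x$ is positive. Following the orbit of $x$, we reach a cycle $O\subset P$ on which $a$ is positive. Along $O$ all the inequalities above are equalities, for every charged curve.

Consider the pairs $(y,I)$ in which $I$ is the light part of a charged cut and $y\in O\cap I$. Choose one with $\#I$ maximal, and let $x\in O$ be the predecessor of $y$. Let $\Delta$ be \emph{any} disc with $\Delta\cap P=I$ and boundary disjoint from $P$. By equality, the component $\Delta'$ of $f^{-1}(\Delta)$ containing $x$ is the light side of a charged curve, and~\eqref{eq:count} is an equality. Maximality of $\#I$ forces $m=1$. So $f$ maps $J\coloneqq\Delta'\cap P$ bijectively onto $I$.

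The pair $(x,J)$ is again maximal, so the argument can be repeated indefinitely. Thus the points of $I$ and $J$ lie in $f^j(P)$ for every $j$, and are periodic. It follows that $J$ is the set of periodic predecessors of the points of $I$. In particular, $J$ does not depend on $\Delta$.

\emph{Step 3: monodromy.} Fix $y_1\in I-\{y\}$, with periodic predecessor $x_1$. By Step~2, neither $x$ nor $x_1$ is critical. Every embedded arc from $y$ to $y_1$ whose interior avoids $P$ lies in some disc $\Delta$ as above. So the lift of every such arc that starts at $x$ ends at $x_1$.

Fix one such arc. Join its interior to the other points of $P$ by disjoint arcs, forming a tree $T$. Lift $T$ starting from $x$. For $z\in P-\{y,y_1\}$, push the original arc along the edge leading to $z$ and across $z$. The result is again embedded, so its lift also ends at the non-critical point $x_1$. Therefore the loop around $z$ lifts to a closed loop. That is, the lifted edge ends at a non-critical preimage of $z$.

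Thus $f$ is a local homeomorphism at every point of the lifted tree, which is therefore a component of $f^{-1}(T)$, of degree $1$. But $f^{-1}(T)$ is connected, because its complement is a disjoint union of open discs. Hence $d=1$, a contradiction.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thm:D}}
By Proposition~\ref{prop:balanced} and Lemma~\ref{lem:drop}, charged curves and all their lifts are balanced. So $b_y$ and $b_x^f$ vanish on charged curves. On the peripheral curve around $z\in P$, the function $b_y$ equals $1-\beta_y$ if $z=y$, and $0$ otherwise. On the same curve, $b_x^f$ equals $(1-\beta_x)/\deg_x$ if $z=f(x)$, and $0$ otherwise. Applying $\omega$ to~\eqref{eq:rel1} and~\eqref{eq:rel2} gives
\[\omega(L)=2(1-\beta_y)\,\psi_y,\qquad\lambda\,\omega(L)=2\,\frac{1-\beta_x}{\deg_x}\,\psi_{f(x)}\qquad(y\in P,\ x\in P').\]
All $\psi_y$ are positive and some $\beta_y$ is less than $1$, so $\omega(L)>0$. Hence all $\beta_y$ are less than $1$, and $\lambda=1$ by~\eqref{eq:zero}. Comparing the two formulas at $y=f(x)$, we find that $w\coloneqq1/(1-\beta)$ satisfies
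\begin{equation}\label{eq:orb}
w(f(x))=\deg_x\cdot w(x)\qquad\text{for all }x\in S^2.
\end{equation}

Every $y\in P$ has an iterated preimage outside $P$. Otherwise its backward orbit would be finite and would contain a cycle of critical points, contradicting~\eqref{eq:orb}. Since $w=1$ outside $P$, the function $w$ takes integer values. So each non-zero $\beta_y$ lies in $[\frac12,1)$.

There is a charged curve, and it is balanced. Each of its sides must therefore contain exactly two points of non-zero mass, both of mass $\frac12$. By~\eqref{eq:orb}, $f$ is a self-covering of an orbifold of signature $(2,2,2,2)$, so it is of Latt\`es type. We have shown that $\lambda(f)\ge1$ implies that $\lambda(f)=1$ and that $f$ is of Latt\`es type.

Conversely, let $f$ be of Latt\`es type, and take $\beta=\frac12$ at the four cone points and $\beta=0$ elsewhere. Then~\eqref{eq:orb} holds~\cite[\S9]{DH}, and it implies~\eqref{eq:beta}. If $\gamma$ is balanced, the components of $f^{-1}(S^2-\gamma)$ have orbifold Euler characteristic $0$. They form a chain of annuli between two discs with two cone points each, so all lifts are balanced. If $\gamma$ is unbalanced, the components over its light side have positive orbifold Euler characteristic, so they are light discs. In both cases $e(\gamma)=0$.

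By~\eqref{eq:key}, $\omega^0(\sfA^jL_0)=\omega^0(L_0)$ for all $j$. The formula in the proof of Lemma~\ref{lem:L0} shows that $L_0\ne0$, so this number is positive. Hence $\lambda(f)\ge1$.\qed

\section{From curves to derivatives}\label{s:mean}
From now on $f$ is not of Latt\`es type, and $\sfX$ is a fixed basis. For $\tau\in\Teich$ put
\[u(\tau)\coloneqq\sum_{\len_\tau(\gamma)<1/2}\frac1{\len_\tau(\gamma)},\]
where the sum runs over simple closed geodesics in the hyperbolic metric of the punctured sphere $\tau$. By the collar lemma these geodesics are disjoint, so there are at most $k$ terms. The function $u$ is $G$-invariant. Its sublevel sets are relatively compact in $\cS$, by Mumford's theorem. Wolpert's inequality gives
\begin{equation}\label{eq:wolpert}
u(\tau)\le Ce^{2\dist(\star,\tau)}.
\end{equation}

\begin{lem}[Drift]\label{lem:drift}
Let $\mathbf 1\in\cE$ be the indicator of the essential cuts. For every $n$ there is $C_n$ such that
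\[\E_v\,u(\sigma_v\tau)\le\|\sfA^n\mathbf 1\|_\infty\,u(\tau)+C_n\qquad\text{for all }\tau.\]
\end{lem}
\begin{proof}
We use~\cite[Theorem~7.1]{DH} in the following form. Let $Y'$ be obtained from a hyperbolic surface $Y$ by removing $m$ points, and let $\gamma$ be a simple closed geodesic of $Y$. Then
\[\frac1{\len_Y(\gamma)}\le\sum\frac1{\len_{Y'}(\gamma')}+C(m),\]
where $\gamma'$ runs over the simple closed geodesics of $Y'$ that are shorter than $1/2$ and homotopic to $\gamma$ in $Y$.

Take for $Y$ the punctured sphere $\sigma_v\tau$, and for $Y'$ the complement of $v^{-1}(P)$ in it. Then $Y'$ covers the punctured sphere $\tau$. Primitive closed geodesics shorter than $1/2$ are simple. So each $\gamma'$ is a lift of a simple geodesic $\gamma_0$ of $\tau$ shorter than $1/2$, and has length $\deg\gamma'\cdot\len_\tau(\gamma_0)$. Thus
\[u(\sigma_v\tau)\le\sum_{\len_\tau(\gamma_0)<1/2}\frac1{\len_\tau(\gamma_0)}\sum_{\gamma'\subset v^{-1}(\gamma_0)}\frac{\mathbf 1(\gamma')}{\deg\gamma'}+C_n.\]
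By~\eqref{eq:A}, the average of the inner sum over $v\in\sfX^n$ is $\sfA^n\mathbf 1(\gamma_0)$.
\end{proof}

\begin{prop}[Mean contraction of the derivative]\label{prop:mean}
There are $C>0$ and $\eta<1$ such that, for all $n$ and $\tau$,
\[\E_v\Big[\|d\sigma_v(\tau)\|\,\big(1+u(\sigma_v\tau)\big)\Big]\le C\eta^n\big(1+u(\tau)\big).\]
\end{prop}
\begin{proof}
By Theorem~\ref{thm:D} there is $m\ge2p+2$ with $\|\sfA^m\mathbf 1\|_\infty\le\frac14$. Let $K\coloneqq C_m>0$, and take averages over $v\in\sfX^m$.

The function $\E_v\|d\sigma_v\|$ is continuous. It is $G$-invariant by~\eqref{eq:section}, and less than $1$ by Lemma~\ref{lem:strict}. So it is bounded by some $\theta<1$ on $\{u\le4K\}$. Put $s\coloneqq(1-\theta)/(4K)$ and $W\coloneqq1+su$. Since $\|d\sigma_v\|\le1$, Lemma~\ref{lem:drift} gives
\[\E_v\big[\|d\sigma_v\|\cdot W\circ\sigma_v\big]\le\E_v\|d\sigma_v\|+s\,(u/4+K).\]
Where $u\le4K$, the right-hand side is at most $\theta+2sK=(1+\theta)/2$. Where $u>4K$, it is at most $1+su/2\le\frac{1+2sK}{1+4sK}W$. In both cases it is at most $\theta'W$, for a constant $\theta'<1$.

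By the chain rule, the same average over words of length $jm$ is at most $(\theta')^jW$. The fewer than $m$ remaining letters cost a bounded factor, by Lemma~\ref{lem:drift}.
\end{proof}

By the Borel--Cantelli lemma, the derivative at any given point decays exponentially along almost every sequence of branches. This is the sense in which $F$ is non-uniformly hyperbolic in every dimension.

\section{Proofs of Theorems~\ref{thm:A} and~\ref{thm:B}}\label{s:AB}
\subsection{Random twisted iterates}
\begin{proof}[Proof of Theorem~\ref{thm:A}]
Choose $\epsilon$ such that $\eta_1\coloneqq(1+\epsilon)\eta<1$. Inductively, write $f_j\simeq v_j\circ h_j$ with $v_j\in\sfX^j$ and $h_j\in G$. The last letter of $v_{j+1}$ is determined by the coset $h_jg_{j+1}H_f$. So each word occurs as $v_n$ with probability at most $((1+\epsilon)/D)^n$.

The map $\sigma_{h_n}$ is an isometry. Integrating Proposition~\ref{prop:mean} along a geodesic and using~\eqref{eq:wolpert}, we get
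\begin{equation}\label{eq:collapse}
\E\dist(\sigma_{f_n}\tau,\sigma_{f_n}\star)\le C\eta_1^n\,e^{3\dist(\star,\tau)}\qquad\text{for all }\tau.
\end{equation}
Choose $\xi\ge1$ such that $\dist(\star,\sigma_{g\circ f}\star)\le\xi$ for all $g$ in the support of $\nu$, and $\dist(\star,\sigma_g\star)\le\xi|g|$ for all $g\in G$. Put $K\coloneqq\lceil\kappa n\rceil$ and $R\coloneqq K\xi+3$, for a small $\kappa>0$ to be chosen.

\emph{The base point does not move far.} Let $\tau_j$ be the image of $\star$ under the pullback map of $g_j\circ f\circ\cdots\circ g_n\circ f$. So $\tau_1=\sigma_{f_n}\star$, and we put $\tau_{n+1}\coloneqq\star$. The points $\tau_j$ and $\tau_{j+1}$ are the images of $\sigma_{g_j\circ f}\star$ and $\star$ under the pullback map of a random twisted iterate of length $n-j$, which is independent of $g_j$. So $\dist(\tau_j,\tau_{j+1})$ is at most $\xi$, and by~\eqref{eq:collapse} its expectation is at most $C\eta_1^{n-j}$. Apply Markov's inequality to the sum of these distances over $j\le n-K$. With probability at least $1-C\eta_1^K$, we obtain
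\begin{equation}\label{eq:near}
\dist(\star,\sigma_{f_n}\star)\le K\xi+1=R-2.
\end{equation}

\emph{A large ball collapses.} The Bers embedding centred at any point has its image between two concentric balls of universal radii, in a normed space of dimension $k$. So Teichm\"uller balls of some fixed small radius $r$ are uniformly bi-Lipschitz to subsets of such a space. Each of them is therefore covered by a bounded number of balls of radius $r/2$. As the metric is geodesic, $B(\star,2R)$ is covered by at most $e^{CR}$ balls of radius $1$ that meet it.

Apply~\eqref{eq:collapse} and Markov's inequality to their centres, and recall that $\sigma_{f_n}$ is $1$-Lipschitz. With probability at least $1-e^{CR}\eta_1^n$, we obtain
\begin{equation}\label{eq:ball}
\sigma_{f_n}\big(B(\star,2R)\big)\subset B(\sigma_{f_n}\star,2).
\end{equation}
For small $\kappa$, both~\eqref{eq:near} and~\eqref{eq:ball} hold outside an event of exponentially small probability.

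\emph{Conclusion.} Assume that both hold, and let $|g|\le K$. Then $\sigma_g$ maps the closed ball $B(\star,R)$ into $B(\star,2R)$. So $\sigma_{g\circ f_n}=\sigma_{f_n}\circ\sigma_g$ maps the compact set $B(\star,R)$ into itself. By Lemma~\ref{lem:strict}, an iterate of this map strictly decreases distances, so that iterate has a unique fixed point in the ball. By uniqueness, this point is fixed by $\sigma_{g\circ f_n}$. Hence $g\circ f_n$ is rational.
\end{proof}

\subsection{Word length}
The Teichm\"uller metric measures a Dehn twist $T^m$ by $\log m$, so word length calls for a larger metric. For a tangent vector $\xi$ to $\Teich$, put
\[\|\xi\|_{\log}\coloneqq\max_\zeta|d\zeta(\xi)/\zeta|,\]
where $\zeta$ runs over the cross-ratios of ordered quadruples of marked points. This norm is $G$-invariant. Let $\dist_{\log}$ be the associated length metric.

\begin{lem}\label{lem:log}
At every $\tau$ we have $\|\xi\|_{\log}\le C(1+u(\tau))\|\xi\|$. For every $g\in G$ we have $|g|\le C(1+\dist_{\log}(\star,\sigma_g\star))$.
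\end{lem}
\begin{proof}
Each $\zeta$ is a holomorphic map to $\C-\{0,1\}$. The hyperbolic density of this domain is at least a constant times $1/\big(|z|(1+|\log|z||)\big)$. By the Schwarz lemma,
\[|d\zeta(\xi)/\zeta|\le C\,(1+|\log|\zeta||)\,\|\xi\|.\]
Place the four points at $0,\zeta,1,\infty$. The round annulus between the radii $|\zeta|$ and $1$ contains an essential round annulus without marked points, of modulus at least $|\log|\zeta||/(2\pi p)$. The geodesic in its homotopy class has length at most $\pi$ divided by this modulus. Hence $|\log|\zeta||\le C(1+u)$, which proves the first claim.

Near each point of the Deligne--Mumford compactification $\overline\cS$ there are coordinates $z_1,\dots,z_k$ with the following properties. The boundary is $\{z_1\cdots z_r=0\}$. The coordinates $z_1,\dots,z_r$ are cross-ratios, and the others are cross-ratios that stay away from $0,1,\infty$. The real oriented blow-up of $\overline\cS$ along the boundary is a compact manifold with corners, with fundamental group $G$. In polar coordinates one sees that any Riemannian metric on it is at most $C\|\cdot\|_{\log}$. The second claim now follows from the \v Svarc--Milnor lemma.
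\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Lemma~\ref{lem:log} and Proposition~\ref{prop:mean}, every path $c$ in $\Teich$ satisfies
\begin{equation}\label{eq:path}
\E_v\len_{\log}(\sigma_v\circ c)\le C\eta^n\int_c(1+u),
\end{equation}
where the integral is with respect to Teichm\"uller length.

Join $\star$ to $\sigma_g\star$ by $|g|$ translates of finitely many fixed paths. Then~\eqref{eq:path} gives
\[\E_v\dist_{\log}(\sigma_v\star,\sigma_v\sigma_g\star)\le C\eta^n|g|.\]
Next, telescope over the suffixes of $v$ as in the proof of~\eqref{eq:near}. Applying~\eqref{eq:path} to fixed paths from $\star$ to the points $\sigma_\sfx\star$, we get
\[\E_v\dist_{\log}(\star,\sigma_v\star)\le C\sum_{j\ge0}\eta^j\le C.\]
Finally, by~\eqref{eq:section} and the $G$-invariance of $\dist_{\log}$,
\[\dist_{\log}(\star,\sigma_{g|_v}\star)\le\dist_{\log}(\star,\sigma_v\star)+\dist_{\log}(\sigma_v\star,\sigma_v\sigma_g\star)+\dist_{\log}(\sigma_{v^g}\star,\star).\]
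Since $v\mapsto v^g$ is a permutation of $\sfX^n$, averaging and Lemma~\ref{lem:log} finish the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:C}}\label{s:C}
\subsection{Dynamical degrees}
Cover $\overline\cS$ by finitely many polydiscs, each relatively compact in a chart that meets $\cS$ in $(\mathbb D^*)^r\times\mathbb D^{k-r}$. Let $\alpha_P$ be the product Poincar\'e form of such a chart.

By the Schwarz lemma, the Teichm\"uller metric is bounded by the Poincar\'e metric of the chart. With~\eqref{eq:wolpert}, this gives $u\le C(1+\max_{i\le r}\log(1/|z_i|))$ on the polydisc. So $(1+u)^{1/2}$ is integrable there with respect to $\alpha_P^k$.

Each coordinate of $\cS\subset\Pone^k$ takes values in $\C-\{0,1\}$. So the Schwarz lemma also bounds the metric $\alpha$ by a multiple of the Teichm\"uller metric. On the polydisc, therefore, $\alpha\le C\alpha_P$. The pullback of $\alpha$ by the branch indexed by $v$ is at most $C\|d\sigma_v\|^2\alpha_P$. By Proposition~\ref{prop:mean}, for $j\ge1$,
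\[\E_v\|d\sigma_v\|^{2j}\le\min\{1,C\eta^n(1+u)\}\le C\eta^{n/2}(1+u)^{1/2}.\]
Summing over branches and polydiscs, we get
\begin{equation}\label{eq:degrees}
\int_{\cT_n}\rho_n^*\alpha^j\wedge\phi_n^*\alpha^{k-j}\le CD^n\eta^{n/2}\qquad(j\ge1).
\end{equation}
Hence $\Theta_j\le D\sqrt\eta<D$.

\subsection{Backward orbits}
Let $\sfx_1,\sfx_2,\dots$ be independent uniform letters, and put $\tau_n\coloneqq\sigma_{\sfx_1}\circ\cdots\circ\sigma_{\sfx_n}(\star)$. By Proposition~\ref{prop:mean}, $\E\dist(\tau_n,\tau_{n+1})\le C\eta^n$. So $\tau_n$ converges almost surely. Let $\mu$ be the law of the image of the limit in $\cS$.

The point $\tau_n$ has the same law as $\sigma_v\star$ for uniform $v\in\sfX^n$. Moreover $\E_v\dist(\sigma_v\tau,\sigma_v\star)\to0$ for every $\tau$. So the law of $\pi(\sigma_v\tau)$ tends to $\mu$. This is the first convergence in Theorem~\ref{thm:C}.

\subsection{Periodic points}
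Let $\mu_n\coloneqq D^{-n}\sum_{t\in\operatorname{Fix}_n}\delta_{\phi_n(t)}$. We bound its total mass from above, and its local mass from below.

A point of $\operatorname{Fix}_n$ lifts to a fixed point of the pullback map of a twisted iterate. By Lemma~\ref{lem:strict}, the derivative there does not have the eigenvalue $1$. So any finite set of solutions of $\phi_n=\rho_n$ persists for the equation $\phi_n=M\circ\rho_n$, when $M\in\mathrm{PGL}_2(\C)^k$ is close to the identity.

For generic $M$, Kleiman's transversality theorem shows that the number of solutions equals the intersection number of the cycle $(\phi_n,\rho_n)_*\cT_n$ with the diagonal of $\Pone^k\times\Pone^k$. Let $\alpha_i$ be the Fubini--Study form of the $i$th factor, normalized to have mass $1$. By~\eqref{eq:degrees},
\[\#\operatorname{Fix}_n\le\int_{\cT_n}\bigwedge_{i=1}^k(\phi_n^*\alpha_i+\rho_n^*\alpha_i)\le D^n\big(1+C\eta^{n/2}\big).\]
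Thus $\limsup\mu_n(\cS)\le1$.

Now let $U$ be an open Euclidean cube in $\C^k$ whose closure lies in $\cS$, and let $V\Subset U$ be open. Lift $\overline U$ to a compact set $\widetilde U\subset\Teich$, and pick $\tau\in\widetilde U$. The diameter of $\sigma_v(\widetilde U)$ tends to $0$ in probability. To see this, apply Proposition~\ref{prop:mean} to a fine finite net and use that $\sigma_v$ is $1$-Lipschitz. The proportion of $v$ with $\pi(\sigma_v\tau)\in V$ is at least $\mu(V)-o(1)$.

Hence at least $(\mu(V)-o(1))D^n$ branches map $\overline U$ into itself. By Brouwer's theorem each of them has a fixed point, and different branches give different points of $\cT_n$. So $\liminf\mu_n(\overline U)\ge\mu(U)$ for all such cubes.

Every vague limit of the $\mu_n$ therefore dominates $\mu$. It has mass at most $1$, so it equals $\mu$. Thus $\mu_n\to\mu$ weakly, and $\#\operatorname{Fix}_n=(1+o(1))D^n$.\qed

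\end{document}
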